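\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\intercal}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Posterior sampling up to the uniqueness threshold\\ in the multiview spiked matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the multiview low-rank spiked matrix model with an arbitrary bounded prior and arbitrary couplings. Replica symmetric formulas give its mutual information and minimum mean-square error, but they do not say when the posterior itself can be computed. We prove that the posterior can be sampled in polynomial time, with inverse-polynomial error in total variation, whenever state evolution has a unique fixed point and this point is stable. The marginal likelihood is obtained to the same relative accuracy. The condition matches the threshold predicted by statistical physics, and it covers regions where diffusion-based samplers are predicted to fail. The same method samples the Ising mixed $p$-spin glass at all temperatures above its dynamical transition. On the technical side, we develop a cavity method for the resolvent of Glauber dynamics, and we show that decay of the overlap under this dynamics suffices for sampling, without any bound on its mixing time.
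\end{abstract}

\section{Introduction}

Low-rank matrix estimation is among the best understood problems of high-dimensional Bayesian inference. Single-letter formulas for the mutual information are known in rank one \cite{dia,lelarge}, in the multiview model of Barbier and Reeves under a positivity condition on the couplings \cite{BR}, and without that condition \cite{CMX}. Approximate message passing (AMP) attains the error given by state evolution \cite{RR}. In rank one, at a stable fixed point, no polynomial of degree $o(n)$ does better \cite{FJSW}. All these results concern a few averages of the posterior, to leading order in $n$. Credible sets and model comparison need the posterior itself, and one would like to know for which parameters it can be computed.

Statistical physics predicts a precise answer \cite{KT,LKZ,ghio}. When state evolution has a second attracting fixed point, either AMP is suboptimal or the posterior shatters into exponentially many clusters, and sampling should be hard. When the fixed point is unique, sampling should be easy. For spin glasses the boundary between the two regimes is the dynamical transition.

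Rigorous results stop short of this boundary in general. Glauber dynamics mixes rapidly when the interactions are weak enough \cite{EKZ,ABXY,AJKPV}. Diffusion samplers driven by AMP give Wasserstein guarantees for the Sherrington--Kirkpatrick (SK) model at $\beta<1$ \cite{EMS1,celentano}, for mixed $p$-spin models at high temperature \cite{EMS2}, and for spiked matrices at large signal-to-noise ratio \cite{MW}. Total variation guarantees were obtained for spherical models \cite{HMP,HMRW}, and recently for SK in part of its high-temperature phase \cite{DLSS}. The arguments based on stochastic localization share one limitation. They need the model to remain easy when any amount of Gaussian side information is added. In sparse matrix estimation and in $p$-spin models this requirement fails strictly inside the uniqueness phase \cite{ghio}.

This work makes two contributions:
\begin{itemize}
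\item A polynomial-time sampler, accurate in total variation, for the multiview model throughout the uniqueness phase, and for Ising mixed $p$-spin glasses up to the dynamical transition. No condition is imposed on the models with added side information.
\item A method in two parts. A cavity recursion shows that Glauber dynamics at equilibrium reduces the overlap to order $n^{-1/2}$ in polynomial time. A sequential importance sampler then turns this single estimate into a sampling algorithm.
\end{itemize}

Several ingredients have a history. The link between reconstruction and relaxation times is from \cite{MM,MS}. Induction on the number of spins was used for spectral gaps in \cite{ABXY}, and guarantees for chains that need not mix appear in \cite{LMRRW}. We also use resolvent norms as in \cite{KV}, pure states and cavity computations in the spirit of \cite{talagrand}, annealed importance sampling and windows of states \cite{neal01,neal94}, and Gaussian conditioning for AMP \cite{bolthausen}. Importance weights were used to correct approximate samplers in \cite{HMP,DLSS}.

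\section{Multiview symmetric spiked matrix model}

\subsection{Problem formulation}

The rows of $X\in\R^{n\times d}$ are i.i.d.\ with a law $p_X$ of bounded support. As in \cite{BR}, the data $D=(\tilde Y,Y_1,\dots,Y_L)$ are
\begin{equation}\label{eq:model}
\tilde Y=XS^{1/2}+\tilde W,\qquad Y_\ell=n^{-1/2}XB_\ell X^\T+W_\ell .
\end{equation}
Here $S$ belongs to the cone $\cS_d^+$ of positive semidefinite matrices, the $B_\ell\in\R^{d\times d}$ are arbitrary, and the noise entries are independent standard Gaussians. Only $n$ grows. Let $\mathsf l(X,D)$ be the likelihood ratio with respect to pure noise, let $Z=\int\mathsf l\,dp_X^{\otimes n}$, and let $\mu_D=\mathsf l\,p_X^{\otimes n}/Z$ be the posterior.

Algorithms use real arithmetic. They can draw Gaussian variables. They can also sample, normalize and compute the mean of the $d$-dimensional laws
\[
\pi_{h,r}(dx)\propto\exp(h\cdot x-\tfrac12x^\T rx)\,p_X(dx),
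\]
which is elementary when $p_X$ has finite support.

We write $|\cdot|$ for the Euclidean or Frobenius norm. The positive constants $c,C$ do not depend on $n$, and ``polynomial'' means at most $n^C$. All statements are for large $n$.

\subsection{State evolution}

For $r\in\cS_d^+$, draw $x\sim p_X$ and $h\sim\mathcal N(rx,r)$. Let $m$ and $V$ be the mean and covariance of the posterior $\pi_{h,r}$, and set
\[
\psi(r)=\E[mm^\T],\qquad \cK_r(\Lambda)=\E[V\Lambda V],\qquad
\cB(q)=\sum_\ell\big(B_\ell qB_\ell^\T+B_\ell^\T qB_\ell\big).
\]
The derivative of $\psi$ at $r$ is $\cK_r$ \cite{RPD}, so $\psi$ is Lipschitz and nondecreasing in the Loewner order. State evolution is the map $r\mapsto S+\cB(\psi(r))$.

\begin{hypothesis}[Uniqueness phase]\label{hyp1}
State evolution has a fixed point $r_\star$ at which $\cB\circ\cK_{r_\star}$ has spectral radius less than one, and one of the following holds:
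\begin{itemize}
\item[(a)] there is no other fixed point;
\item[(b)] $d=1$, $S=0$, $p_X$ is centered, and the only other fixed point is $r=0$, which is unstable: $\cB(\cK_0(1))>1$.
\end{itemize}
\end{hypothesis}

\subsection{Statement of main results}

\begin{theorem}[Posterior sampling]\label{thm1}
Assume hypothesis~\ref{hyp1}. For every $A>0$ there is a randomized polynomial-time algorithm which, given $D$, returns $\hat X$ and $\hat Z$ such that
\[
\E\,\big\|\mathrm{Law}(\hat X\mid D)-\mu_D\big\|_{\rm TV}\le n^{-A},\qquad \E\,|\hat Z/Z-1|\le n^{-A}.
\]
\end{theorem}

In particular, any bounded and efficiently computable function can be integrated against the posterior to inverse-polynomial accuracy. For $\mathbb Z_2$ synchronization, $\cB(q)=\lambda q$ and $\psi$ is strictly concave with $\psi'(0)=1$ \cite{DAM}. The theorem then applies at every $\lambda\ne1$.

The proof handles tensor observations when the prior is centered and $S=0$. This gives a result for spin glasses with no planted signal. Let $\xi(q)=\sum_{p=2}^P\beta_p^2q^p$, and for $x\in\{\pm1\}^n$ let
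\[
\mathcal H(x)=\sum_{p=2}^P\beta_p\,n^{(1-p)/2}\sum_{i_1,\dots,i_p\text{ distinct}}g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
\]
with independent standard Gaussian couplings $g$.

\begin{theorem}[Sampling up to the dynamical transition]\label{thm2}
Assume that $\xi''(0)<1$ and that, for $G\sim\mathcal N(0,1)$,
\[
\E\tanh\big(\xi'(q)+\sqrt{\xi'(q)}\,G\big)<q\qquad\text{for all }q\in(0,1].
\]
Then the conclusion of theorem~\ref{thm1} holds for the Gibbs measure proportional to $e^{\mathcal H}$ and for its partition function, with expectations taken over the couplings.
\end{theorem}

For the pure $p$-spin model this is the range $\beta<\beta_d$ below the dynamical threshold of \cite{KT}. We claim no priority for the special case of SK.

Both theorems are proved by importance sampling. A \emph{weighted sampler} is an algorithm that outputs a configuration $x$ and a weight $\Omega>0$ with $\E[\Omega f(x)\mid D]=Z\,\mu_D(f)$ for all bounded $f$. Its \emph{tilted law} $\Pb^*$ is the law of $D$ and of the whole run when $D$ is pure noise, reweighted by $\Omega$. Under $\Pb^*$ the pair $(x,D)$ follows the model. The next lemma is standard; see \cite{CD}.

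\begin{lemma}[From weights to samples]\label{lem:is}
Suppose that for every $A$ there are a polynomial-time weighted sampler and a constant $C$ with $\Pb^*(\Omega>n^CZ)\le n^{-A}$. Then the conclusion of theorem~\ref{thm1} holds.
\end{lemma}

\begin{proof}
Make $n^{C+2A}$ independent runs. Let $\hat Z$ be their average weight, and select one output with probability proportional to its weight. Splitting $\Omega$ at $n^CZ$ gives
\[
\E\big[|\hat Z/Z-1|\,\big|\,D\big]\le n^{-A}+2\Pb^*(\Omega>n^CZ\mid D).
\]
By unbiasedness, $\E[(\hat Z/Z)f(\hat X)\mid D]=\mu_D(f)$. Hence the same quantity bounds the total variation error.
\end{proof}

\section{The cavity method, for dynamics}\label{sec:cavity}

\subsection{Centered model}

Let $x_1,\dots,x_n\in\R^d$ be independent spins. The law $\pi_i$ of $x_i$ has mean zero and covariance $V_i$, and $|x_i|\le\rho$. Fix finitely many multilinear forms $T_\ell$ of orders $p_\ell\ge2$. For every $\ell$ and every tuple of \emph{distinct} indices, we observe $n^{(1-p_\ell)/2}T_\ell(x_{i_1},\dots,x_{i_{p_\ell}})$ in standard Gaussian noise. We write these data as $Y=\Phi(x)+W$.

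For $I\subseteq[n]$, let $Y_I$ collect the entries with all indices in $I$, and let $\Pb_I$ be the law of $(x_I,Y_I)$. The overlap of two configurations on $I$ is $Q=\frac1n\sum_{i\in I}x_i\tilde x_i^\T$. For $i\notin I$, the entries with one index equal to $i$ and the others in $I$ have mean $\Psi(x_I)x_i$, where $\Psi(x_I)$ is a linear map satisfying
\begin{equation}\label{eq:Psi}
\Psi(x)^\T\Psi(\tilde x)=\cB(Q)+O(1/n),\qquad
z^\T\cB(Q)\tilde z:=\sum_\ell\sum_{a\le p_\ell}\big\langle T^a_\ell z,\,Q^{\otimes(p_\ell-1)}\,T^a_\ell\tilde z\big\rangle .
\end{equation}
Here $T^a_\ell z$ is $T_\ell$ with $z$ inserted in slot $a$. The polynomial map $\cB$ vanishes at $0$ and is nondecreasing on $\cS_d^+$. Its linear part $\cB_1$ comes from the matrix views and has the form given earlier. Let $\psi_i$ be the function $\psi$ for the prior $\pi_i$.

\begin{hypothesis}[Centered uniqueness]\label{hyp2}
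The averages $\frac1n\sum_i\psi_i$ converge pointwise to a function $\psi_\infty$. The only solution in $\cS_d^+$ of $q=\psi_\infty(\cB(q))$ is $q=0$. There are $\Delta\succ0$ and $\theta<1$ with $\frac1n\sum_iV_i\cB_1(\Delta)V_i\preceq\theta\Delta$.
\end{hypothesis}

We assume this in sections~\ref{sec:cavity} and~\ref{sec:sampler}. The priors may depend on $n$. The speed of convergence to $\psi_\infty$ affects only how large $n$ must be, not the exponents.

On the system $I$, let $\E_i$ denote conditional expectation given $(x_{I\setminus i},Y_I)$. Glauber dynamics is described by
\[
\cL=\sum_{i\in I}(1-\E_i),\qquad \cE(G)=\E[G\cdot\cL G]=\sum_{i\in I}\E|G-\E_iG|^2 .
\]
Functions may depend on $Y_I$ and may take values in a Hilbert space. For a bounded weight $\omega(x,Y_I)\ge1$ and a time $\tau>0$, let $R=(\omega+\tau\cL)^{-1}\omega$. This is a Markov kernel. It is self-adjoint on $L^2(\omega\Pb_I)$, with $0\preceq R\preceq1$. Define
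\begin{equation}\label{eq:var}
\|F\|_{\omega,\tau}^2:=\E[\omega F\cdot RF]=\max_G\big\{\E[\omega(2F\cdot G-|G|^2)]-\tau\cE(G)\big\}.
\end{equation}
The maximum is attained at $G=RF$, and the norm is nonincreasing in $\tau$.

The \emph{$R$-pair} is the measure under which $(x,Y_I)\sim\omega\Pb_I$ and $\tilde x\sim R(x,\cdot)$. The \emph{$R^2$-pair} is defined in the same way. It is also the law of two independent draws from $R(x,\cdot)$. Taking $G=F$ in \eqref{eq:var} shows that the $R$-pair satisfies
\begin{equation}\label{eq:move}
\textstyle\int|F(x)-F(\tilde x)|^2\le2\tau\cE(F).
\end{equation}

\subsection{Removing a block of spins}

Split $I=J\cup K$ with $|K|=k\ge1$, and write $z=x_K$ and $x'=x_J$. Let $Y^K$ be the entries of $Y_I$ that have an index in $K$, and let $\Phi^K$ be their mean. Set
\begin{equation}\label{eq:w}
H(z,x')=\langle Y^K,\Phi^K\rangle-\tfrac12|\Phi^K|^2,\qquad w(x')=\int e^{H(z,x')}\pi_K(dz),
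\end{equation}
where $\pi_K=\bigotimes_{i\in K}\pi_i$. Under the \emph{cavity law} $\Pb_\circ$, the pair $(x',Y_J)$ has law $\Pb_J$ and $Y^K$ is independent pure noise. Thus $\Pb_I=e^H\pi_K\otimes\Pb_\circ$.

We have $|\Phi^K|^2\le Ck$. Also $\int\Phi^Kd\pi_K=0$, because the spins are centered and the indices are distinct. By Jensen's inequality and a Gaussian integral,
\begin{equation}\label{eq:wbounds}
w\ge e^{-Ck},\qquad \E_\circ[w\mid x',Y_J]=1,\qquad \E_\circ[w^2\mid x',Y_J]\le e^{Ck}.
\end{equation}
Let $\cE_\circ$ be the Dirichlet form of the system $J$, averaged over $Y^K$ under $\Pb_\circ$.

\begin{lemma}[Comparison of Dirichlet forms]\label{lem:comp}
There is an event $\mathcal A$, depending only on $Y^K$, with $\Pb_I(\mathcal A^c)\le e^{-cn}$ and the following property. For every bounded $G$, the function $\bar G=\one_{\mathcal A}\E[G\mid x',Y_I]$ satisfies
\[
\cE_\circ(\bar G)+\E\big[\one_{\mathcal A}|G-\bar G|^2\big]\le e^{Ck}\cE(G).
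\]
\end{lemma}

\begin{proof}
Split $Y^K$ into blocks according to the view and to the slots that carry an index in $K$. Let $\mathcal A$ be the event that each block, as a multilinear form, is at most $C\sqrt n$ on unit vectors. A net argument gives the probability bound. We work on $\mathcal A$, and use that the columns of $z$ and $x'$ have norms at most $\rho\sqrt k$ and $\rho\sqrt n$.

Entries with at least two indices in $K$ contribute at most $Ck$ to $|H|$. Hence the conditional law $p(dz\mid x')$ of $z$ has density $e^{O(k)}$ with respect to a product measure. The Efron--Stein inequality for that product measure gives
\begin{equation}\label{eq:local}
\E[\one_{\mathcal A}|G-\bar G|^2]\le e^{Ck}\sum_{i\in K}\E|G-\E_iG|^2 .
\end{equation}

For $l\in J$, let $x'^{l}$ denote $x'$ with spin $l$ replaced. Let $\delta_l$ be the supremum of $|H(z,x')-H(z,x'^l)|$ over $z$ and over the new spin. The term $|\Phi^K|^2$ changes by $O(k/n)$. The term $\langle Y^K,\Phi^K\rangle$ is affine in each spin. Its gradient in $x'$ has squared norm at most $Ck$ for every $z\in[-\rho,\rho]^{dk}$. The norm of its gradient in spin $l$ is largest at one of the $2^{dk}$ vertices of this cube. Therefore $\delta_l\le C\sqrt k$ and $\sum_l\delta_l^2\le e^{Ck}$.

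The density of $p(\cdot\mid x'^l)$ with respect to $p(\cdot\mid x')$ lies between $e^{-2\delta_l}$ and $e^{2\delta_l}$. It follows that
\[
|\bar G(x')-\bar G(x'^l)|^2\le e^{Ck}\Big\{\int|G(z,x')-G(z,x'^l)|^2p(dz\mid x')+\delta_l^2\int|G(z,x')-\bar G(x')|^2p(dz\mid x')\Big\}.
\]
The heat-bath kernels at $l$ in the systems $J$ and $I$ also differ by a factor at most $e^{2\delta_l}$. Integrate over the new spin and over $\Pb_\circ$, insert the factor $we^{Ck}\ge1$, and sum over $l$. The first terms are bounded by $e^{Ck}\cE(G)$, and the second terms are bounded using \eqref{eq:local}.
\end{proof}

\subsection{Decay of the overlap}

We first need a decomposition into pure states with exponentially small error.

\begin{lemma}[Pure states]\label{lem:pure}
Let $\nu$ be a probability measure and $f$ a map into the unit ball of a Hilbert space. Let $\delta\in(0,1)$ and $u\ge\log(2/\delta)$. There are a set $B$ with $\nu(B)\ge e^{-5u/\delta}$ and a point $f_B$ of the unit ball such that
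\[
\nu\big(\langle v,f-f_B\rangle>2\sqrt\delta\,\big|\,B\big)\le e^{-u}\qquad\text{for all }|v|\le1 .
\]
\end{lemma}

\begin{proof}
Let $\bar f(B')$ be the mean of $f$ on a set $B'$. Choose $B_0$ that maximizes $|\bar f(B_0)|^2+\frac{\delta}{2u}\log\nu(B_0)$ up to an error $\delta$. Comparison with the whole space gives $\nu(B_0)\ge e^{-4u/\delta}$. Set $f_B=\bar f(B_0)$ and $B=B_0\cap\{\langle f-f_B,f_B\rangle\ge-\delta\}$. The variable $\langle f-f_B,f_B\rangle$ is centered on $B_0$ and at most one, so $\nu(B\mid B_0)\ge\delta/2\ge e^{-u}$.

If $B'\subseteq B$ and $\nu(B'\mid B)\ge e^{-u}$, near-maximality gives $|\bar f(B')|^2\le|f_B|^2+2\delta$. Hence
\[
|\bar f(B')-f_B|^2=|\bar f(B')|^2-|f_B|^2-2\langle\bar f(B')-f_B,f_B\rangle\le4\delta .
\]
The subset of $B$ on which $\langle v,f-f_B\rangle>2\sqrt\delta$ cannot satisfy this bound, so it has relative mass less than $e^{-u}$.
\end{proof}

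\begin{proposition}[Macroscopic decay]\label{prop:macro}
Take $\omega=1$. For all $\eps,A>0$ there is a polynomial $\tau_0$ such that, for all $I$ and $\tau\ge\tau_0$, both the $R$-pair and the $R^2$-pair satisfy $\Pb(|Q|>\eps)\le n^{-A}$.
\end{proposition}

\begin{proof}
For $q\in\cS_d^+$, let $\mathsf D(q)$ be the following statement. For all $\eps,A>0$ there is a polynomial $\tau$ such that, with $s=A\log n$, the $R$-pair on every $I$ satisfies
\begin{equation}\label{eq:D}
\E\exp(s\,e^\T Qe)\le\exp\big(s(e^\T qe+\eps)\big)\qquad\text{for all unit vectors }e .
\end{equation}
The kernel $\exp(s\,e^\T Qe)$ is positive definite. Hence \eqref{eq:D} persists for larger $\tau$ and for the $R^2$-pair. By Markov's inequality, $\mathsf D(q)$ makes the probability of $e^\T Qe>e^\T qe+\eps$ smaller than any prescribed power of $n$.

The statement $\mathsf D(\rho^2\Id)$ is trivial. We show that $\mathsf D(q)$ implies $\mathsf D(\psi_\infty(\cB(q)))$.

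Fix $\eps,A,e$ and a block $K\subseteq I$ of size $k=\lceil k_0\log n\rceil$. We choose $\delta$ small in terms of $\eps$, then $k_0$ large, and finally a polynomial $\tau$ from $\mathsf D(q)$. Write
\[
Q_K=\frac1k\sum_{i\in K}z_i\tilde z_i^\T,\qquad\psi_K=\frac1k\sum_{i\in K}\psi_i(\cB(q)).
\]
Draw $x^\circ\sim R(x',\cdot)$, using the kernel of the cavity system $J=I\setminus K$ at time $\tau$.

\emph{Step 1: the cavity posterior.} Let $\nu$ be the law of $x'$ given $(Y_J,x^\circ)$. Apply lemma~\ref{lem:pure} to a fixed multiple of $f=(x'/\sqrt n,\Psi(x'))$, with $u=C_1k$ for a large constant $C_1$. Repeat on what remains, until its mass is at most $n^{-\rho^2A}$. This produces pieces $B$ of inverse-polynomial mass. Denote the center of a piece by $(m,M)$.

For two independent draws $x',x''$ from a piece, condition on one of them and apply the lemma to the other. Outside probability $Ce^{-u}$ we obtain
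\begin{equation}\label{eq:purity}
|Q-m^\T m|+|\Psi(x')^\T\Psi(x'')-M^\T M|+|(\Psi(x')-M)^\T(\Psi(x'')-M)|\le C\sqrt\delta .
\end{equation}
Two independent draws from $\nu$ form an $R^2$-pair, and they both fall in $B$ with probability $\nu(B)^2$. Apply $\mathsf D(q)$, with a large enough exponent, to a finite net of unit vectors. Outside an event of probability $n^{-\rho^2A}$ for $(Y_J,x^\circ)$, every piece then satisfies $m^\T m\preceq q+C\sqrt\delta\,\Id$. By \eqref{eq:Psi} and \eqref{eq:purity}, it also satisfies $M^\T M\preceq\cB(q)+C\sqrt\delta\,\Id$.

\emph{Step 2: the block.} Condition on $(Y_J,x^\circ)$ and on such a piece. Compare the law of $(z,Y^K)$ with a surrogate law. In the surrogate, spin $i\in K$ is observed through $Mz_i$ plus noise, and the entries with several indices in $K$ are pure noise. The second moment of the likelihood ratio, under the surrogate, is
\[
\E\exp\Big(\sum_{i\in K}z_i^\T(\Psi(x')-M)^\T(\Psi(x'')-M)z_i+O(k^2/n)\Big)\le2e^{C\sqrt\delta k}.
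\]
Here we used \eqref{eq:purity}, the fact that the exponent is always $O(k)$, and the choice of $C_1$.

In the surrogate, the spins pass through independent Gaussian channels with signal-to-noise matrix $M^\T M$. Let $\hat z_i$ be the surrogate posterior means. Let $(v_i)$ be any randomized function of $Y^K$ with $|v_i|\le\rho$. For small $\delta$, Hoeffding's inequality shows that each of the bounds
\[
\frac1k\sum_i(e\cdot\hat z_i)^2\le e^\T\psi_Ke+2\eps,\qquad\frac1k\sum_i(e\cdot v_i)\,e\cdot(z_i-\hat z_i)\le\eps
\]
fails with surrogate probability at most $e^{-c\eps^2k}$. By Cauchy--Schwarz, each fails with true probability at most $2e^{-c\eps^2k/4}$. This is less than $n^{-\rho^2A}$ for large $k_0$.

Let $\tilde z$ be a conditionally independent copy of $z$, given $Y^K$ and the present conditioning. We have
\[
z_i\tilde z_i^\T=\hat z_i\hat z_i^\T+(z_i-\hat z_i)\tilde z_i^\T+\hat z_i(\tilde z_i-\hat z_i)^\T .
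\]
Take $v=\tilde z$ and $v=\hat z$, and use the symmetry between $z$ and $\tilde z$. This gives $e^\T Q_Ke\le e^\T\psi_Ke+4\eps$ outside probability $Cn^{-\rho^2A}$.

Let $F$ be a Hilbert-valued map with $F(z)\cdot F(\tilde z)=\exp(s\,e^\T Q_Ke)$, so that $|F|^2\le n^{\rho^2A}$. Let $\mathcal G=\sigma(Y_I,x^\circ)$. Revealing the piece can only increase the norm of a conditional expectation. Hence
\begin{equation}\label{eq:block}
\E\big|\E[F\mid\mathcal G]\big|^2\le\exp\big(s(e^\T\psi_Ke+4\eps)\big)+C .
\end{equation}

\emph{Step 3: back to the full dynamics.} On the system $I$, let $G=(1+\tau'\cL)^{-1}F$. Then $|G|\le\|F\|_\infty$ and $\cE(G)\le\|F\|_\infty^2/\tau'$. By lemma~\ref{lem:comp}, \eqref{eq:move} and \eqref{eq:wbounds},
\[
\E|G-\bar G(x^\circ)|\le\E|G-\bar G(x')|+\E_\circ\big[w(x')\,|\bar G(x')-\bar G(x^\circ)|\big]\le e^{Ck}\sqrt{(1+\tau)\cE(G)}+e^{-cn}\|F\|_\infty .
\]
For a large enough polynomial $\tau'$, this is at most $1/(2\|F\|_\infty)$. Since $\bar G(x^\circ)$ is $\mathcal G$-measurable,
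\[
\|F\|_{1,\tau'}^2=\E[F\cdot G]\le\E\big[\E[F\mid\mathcal G]\cdot G\big]+1 .
\]
As $\E|G|^2\le\E[F\cdot G]$, we obtain $\|F\|^2_{1,\tau'}\le\E|\E[F\mid\mathcal G]|^2+2$. Together with \eqref{eq:block}, this shows that the $R$-pair at time $\tau'$ satisfies
\[
\E\exp\big(s\,e^\T(Q_K-\psi_K)e\big)\le e^{5\eps s}\qquad\text{for every block }K .
\]
Partition $I$ into blocks, leaving fewer than $k$ indices out. Then $Q=\frac kn\sum_KQ_K+o(1)$ and $\frac kn\sum_K\psi_K\preceq\psi_\infty(\cB(q))+o(1)$. Jensen's inequality now gives $\mathsf D(\psi_\infty(\cB(q)))$.

\emph{Conclusion.} The iterates of $\psi_\infty\circ\cB$ from $\rho^2\Id$ decrease to a fixed point, which is $0$. Hence $\mathsf D(0)$ holds. Take $s=(2A/\eps)\log n$, and let $j$ be the least even integer above $s\eps$. All moments of a diagonal entry $Q_{aa}$ are nonnegative, being integrals of positive definite kernels. Thus
\[
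\E Q_{aa}^j\le j!\,s^{-j}\,\E e^{sQ_{aa}}\le(C\eps)^j .
\]
Cauchy--Schwarz for the positive operators $R$ and $R^2$ gives the same bound for $\E Q_{ab}^j$. Markov's inequality finishes the proof, after rescaling $\eps$.
\end{proof}

\subsection{Decay to the scale $n^{-1/2}$}

We now reach the optimal scale. To obtain tail bounds later, we allow a polynomial change of measure. Its dependence on spin $i$ is measured by
\[
\eta_i(\omega)=\E\Var\big(\sqrt\omega\,\big|\,x_{I\setminus i},Y_{I\setminus i}\big).
\]

\begin{proposition}[Microscopic decay]\label{prop:micro}
For every $A$ there are a polynomial $\tau$ and a constant $C$ such that, for every $I$ and every weight $1\le\omega\le n^A$,
\[
\frac1{n^2}\sum_{i,j\in I}\|x_i\cdot x_j\|^2_{\omega,\tau}\le\frac Cn\Big(\E\omega+\sum_{i\in I}\eta_i(\omega)\Big).
\]
The left side is the integral of $|Q|^2$ under the $R$-pair.
\end{proposition}

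\begin{proof}
Write $\eta_i=\eta_i(\omega)$. For $J\subseteq I$, let $\omega_J=\E[\omega\mid x_J,Y_J]$. The spins and noise entries are independent, and conditional root mean square is a contraction in $L^2$. Therefore
\begin{equation}\label{eq:hell}
\eta_i(\omega_J)\le\eta_i,\qquad\E\big(\sqrt{\omega_J}-\sqrt{\omega_{J\setminus i}}\big)^2\le2\eta_i .
\end{equation}
Let $b(\tau)$ be the supremum of
\[
\frac1{n^2}\sum_{i,j\in J}\|(e\cdot x_i)(e'\cdot x_j)\|^2_{\omega_J,\tau}=\int(e^\T Qe)(e'^\T Qe')
\]
over $J\subseteq I$ and over vectors with $e^\T\Delta e=e'^\T\Delta e'=1$. The integral is under the $R$-pair on $J$. By the triangle inequality, $\int|Q|^2\le Cb(\tau)$. We shall find constants $M$ and $\theta'<1$ and a polynomial $\tau_0$ such that
\begin{equation}\label{eq:rec}
b(M\tau)\le\theta'b(\tau)+\frac Cn\Big(\E\omega+\sum_i\eta_i\Big)\qquad\text{for }\tau\ge\tau_0 .
\end{equation}
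Since $b(\tau_0)\le C\E\omega$, iterating $O(\log n)$ times proves the proposition.

We choose a small $\eps$, then a small $\eps_1$ and a large $w_0$, and finally $M$. Since $\omega_J\ge1$, the positive kernel $(\omega_J+\tau\cL)^{-1}$ is dominated by $(1+\tau\cL)^{-1}$. So the weighted pairs are at most $n^{3A}$ times the unweighted ones. By proposition~\ref{prop:macro}, we can take $\tau_0\ge n^{2A+1}$ such that all the weighted $R$- and $R^2$-pairs satisfy
\begin{equation}\label{eq:tail}
\textstyle\int\one\{|Q|>\eps_1\}\le n^{-2},\qquad\text{and hence, for the $R$-pairs,}\qquad\int|Q|^3\le C\eps_1b(\tau)+C/n .
\end{equation}

Fix $J$, a block $K=\{i,j\}\subseteq J$, and $F=(e\cdot x_i)(e'\cdot x_j)$. Let $G$ be the maximizer in \eqref{eq:var} for $(\omega_J,M\tau)$, so that $|G|\le C$. From now on $R$ is the kernel on $J'=J\setminus K$ with weight $\omega'=\omega_{J'}$ and time $\tau$. We write
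\[
\langle f\rangle=\E_\circ[\omega'f],\qquad\varphi(x')=\int Fe^H\,d\pi_K .
\]

\emph{Step 1: passing to the cavity.} We have $|2FG-G^2|\le C|G|$. Factor $\omega_J-\omega'$ as a difference of squares, and apply Cauchy--Schwarz and \eqref{eq:hell}. This gives
\[
\E[\omega_J(2FG-G^2)]\le\E[\omega'(2FG-(1-\eps)G^2)]+C_\eps(\eta_i+\eta_j).
\]
By lemma~\ref{lem:comp}, $2\E[\omega'F(G-\bar G)]\le\frac12M\tau\cE(G)+C/n$ and $\cE(G)\ge c\,\cE_\circ(\bar G)$. Also $\E[\omega'F\bar G]=\langle\varphi\bar G\rangle$ and $\E[\omega'G^2]\ge\langle w\bar G^2\rangle$. Hence
\begin{equation}\label{eq:s1}
\|F\|^2_{\omega_J,M\tau}\le2\langle\varphi\bar G\rangle-(1-\eps)\langle w\bar G^2\rangle-cM\tau\cE_\circ(\bar G)+C_\eps(\eta_i+\eta_j+1/n).
\end{equation}

\emph{Step 2: averaging over the fast motion.} The identity $\omega'(\varphi-R\varphi)=\tau\cL R\varphi$ implies $\tau\cE_\circ(R\varphi)\le\langle\varphi R\varphi\rangle$. It also implies
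\[
2\langle(\varphi-R\varphi)\bar G\rangle\le\eps\langle\varphi R\varphi\rangle+\eps^{-1}\tau\cE_\circ(\bar G).
\]
Let $\bar w=R\min(w,w_0)$, which is at least $c$ by \eqref{eq:wbounds}. By reversibility and \eqref{eq:move},
\[
\langle\bar w\bar G^2\rangle\le(1+\eps)\langle w\bar G^2\rangle+4w_0\eps^{-1}\tau\cE_\circ(\bar G).
\]
For large $M$, both multiples of $\tau\cE_\circ(\bar G)$ are absorbed in \eqref{eq:s1}. Maximizing pointwise over $\bar G$ leaves
\begin{equation}\label{eq:s2}
\|F\|^2_{\omega_J,M\tau}\le(1+3\eps)\big\langle(R\varphi)^2/\bar w\big\rangle+\eps\langle\varphi R\varphi\rangle+C_\eps(\eta_i+\eta_j+1/n).
\end{equation}

\emph{Step 3: removing $\bar w$.} Given $(x',Y_{J'})$, we view $w$ and $\varphi$ as functions of the Gaussian vector $Y^K$. The kernel $R$ does not depend on $Y^K$. The Wiener chaos components of order $a$ of $e^{H(z,x')}$ and $e^{H(\tilde z,\tilde x')}$ have inner product $\chi^a/a!$, where
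\begin{equation}\label{eq:chi}
\chi=\langle\Phi^K(z,x'),\Phi^K(\tilde z,\tilde x')\rangle=z_i^\T\cB(Q)\tilde z_i+z_j^\T\cB(Q)\tilde z_j+O(1/n).
\end{equation}
In particular, $Rw$ has conditional mean one. By \eqref{eq:tail}, its conditional variance is at most $C\eps_1$ outside a set of $(x',Y_{J'})$ of weighted mass $1/n$. The conditional mean of $|Rw-\bar w|$ is at most $C/w_0$. Outside the exceptional set, the event $\{\bar w<1-\eps\}$ therefore has conditional probability at most $p_0=C(\sqrt{\eps_1}+1/w_0)/\eps$.

Let $\varphi_2$ be the part of $\varphi$ of chaos order at most two. Gaussian hypercontractivity bounds the conditional $L^4$ norm of $R\varphi_2$ by three times its conditional $L^2$ norm. By \eqref{eq:chi} and $R^2\preceq R$, the remainder satisfies $\langle(R\varphi-R\varphi_2)^2\rangle\le C\int|Q|^3+C\E\omega/n$. The conditional second moment of $R\varphi$ is always bounded. Consequently
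\[
\big\langle(R\varphi)^2\one\{\bar w<1-\eps\}\big\rangle\le18\sqrt{p_0}\,\langle\varphi R\varphi\rangle+C\textstyle\int|Q|^3+C\E\omega/n .
\]
Take $\eps_1$ and $1/w_0$ small enough. Then \eqref{eq:s2} and \eqref{eq:tail} give
\begin{equation}\label{eq:s3}
\|F\|^2_{\omega_J,M\tau}\le(1+C\eps)\langle\varphi R\varphi\rangle+\eps b(\tau)+C_\eps(\eta_i+\eta_j+\E\omega/n),
\end{equation}
where $C$ does not depend on $\eps$.

\emph{Step 4: the linearized recursion.} The spins are centered, so expanding $e^\chi$ yields
\[
\langle\varphi R\varphi\rangle=\int\big(e^\T V_i\cB_1(Q)V_ie\big)\big(e'^\T V_j\cB_1(Q)V_je'\big)+O\Big(\int|Q|^3+\frac{\E\omega}n\Big).
\]
Each factor in the first integral is a sum of terms of the form $v^\T Qv$. By the definition of $b$, that integral is at most
\[
b(\tau)\big(e^\T V_i\cB_1(\Delta)V_ie\big)\big(e'^\T V_j\cB_1(\Delta)V_je'\big).
\]
Sum over $i\ne j$ and divide by $n^2$. Hypothesis~\ref{hyp2} bounds the result by $\theta^2b(\tau)$. The terms $i=j$ contribute $O(\E\omega/n)$. With \eqref{eq:tail} and \eqref{eq:s3}, this proves \eqref{eq:rec} for $\theta'=\theta^2+C\eps<1$.
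\end{proof}

\section{From decay of the overlap to sampling}\label{sec:sampler}

\subsection{The weighted sampler}

We add the spins one at a time, in uniformly random order. Let $I_j$ be the set of the first $j$ indices, and let $i_j$ be the $j$-th index. Draw the first spin from its prior. Given a configuration $x^{(j)}$ on $I_j$, proceed as follows.
\begin{enumerate}
\item Draw $u$ uniformly in $[N]$. Build a trajectory $\Gamma_j=(\gamma_1,\dots,\gamma_N)$ of the Glauber chain $1-\cL/j$ on $I_j$ with $\gamma_u=x^{(j)}$, by running the chain independently forward and backward from $x^{(j)}$.
\item With $K=\{i_{j+1}\}$ and $w$ as in \eqref{eq:w}, set $\Omega_j=\frac1N\sum_tw(\gamma_t)$.
\item Draw $v\in[N]$ with probability proportional to $w(\gamma_v)$. Draw $z$ from the law proportional to $e^{H(z,\gamma_v)}\pi_K(dz)$. Set $x^{(j+1)}=(z,\gamma_v)$.
\end{enumerate}
The output is $x^{(n)}$, with weight $\Omega=\prod_j\Omega_j$.

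Start from pure noise data and reweight by $\Omega$. Each factor $\Omega_j$ has conditional mean one, and it cancels the normalizations in the third instruction. So under $\Pb^*$ the index $v$ is uniform, $z$ follows its prior, and the new data follow the model with signal $(z,\gamma_v)$. By induction and reversibility, given the order, $(x^{(j)},Y_{I_j})$ has law $\Pb_{I_j}$ and $\Gamma_j$ is stationary. In particular, the algorithm is a weighted sampler.

Read backward, $\Pb^*$ is the following Markov chain on the states $\mathsf s_j=(I_j,x^{(j)},Y_{I_j})$. Choose $i_j$ uniformly in $I_j$, and delete that spin and its data. Place the remaining configuration at a uniform position $v$ and extend it to a trajectory $\Gamma_{j-1}$. Then read off the configuration at an independent uniform position $u$.

\subsection{Upper bound on the weight}

\begin{proposition}[Polynomial weights]\label{prop:weight}
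For every $A$ there are a polynomial $N$ and a constant $C$ such that $\Pb^*(\Omega>n^C)\le n^{-A}$.
\end{proposition}

\begin{proof}
Write $[f]_j$ for the average of a function along $\Gamma_j$, and set
\[
c_j=\frac1{N^2}\sum_{t,t'}|Q(\gamma_t,\gamma_{t'})|^2=\frac1{n^2}\sum_{i,i'\in I_j}[x_i\cdot x_{i'}]_j^2 .
\]
Condition on the run up to $\Gamma_j$ and on $i_{j+1}$. Under $\Pb^*$, the new data have density $\Omega_j$ with respect to pure noise. Since the new spin is centered, \eqref{eq:Psi} shows that the conditional mean of $\Omega_j$ is
\[
\frac1{N^2}\sum_{t,t'}\iint\exp\big(z^\T\Psi(\gamma_t)^\T\Psi(\gamma_{t'})\tilde z\big)\,\pi_K(dz)\pi_K(d\tilde z)\le e^{C(c_j+1/n)}.
\]
Thus $\Omega\exp(-C-C\sum_jc_j)$ has mean at most one. It remains to show that $\sum_jc_j=O(\log n)$ outside probability $n^{-A}$. For this it suffices to prove that every event $\mathcal T$ with $\Pb^*(\mathcal T)\ge n^{-A}$ satisfies
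\begin{equation}\label{eq:cond}
\E^*\Big[\sum_jc_j\,\Big|\,\mathcal T\Big]\le C\log n ,
\end{equation}
with $C$ independent of $\mathcal T$.

\emph{Step 1: an entropy budget.} Let $\Theta=\one_{\mathcal T}/\Pb^*(\mathcal T)$. For a collection $\mathsf a$ of variables, set $\Theta_{\mathsf a}=\E^*[\Theta\mid\mathsf a]$ and $\mathrm{Ent}(\mathsf a)=\E^*[\Theta_{\mathsf a}\log\Theta_{\mathsf a}]$. Let $\mathsf a_j=(I_j,Y_{I_j},\Gamma_j)$, and let $\mathsf s_j^-$ be $\mathsf s_j$ with spin $i_j$ and its data deleted. The backward chain passes through the collections
\[
\cdots\to\mathsf a_j\to(\mathsf a_j,u)\to\mathsf s_j\to(\mathsf s_j,i_j)\to(\mathsf s_j^-,i_j)\to(\mathsf s_j^-,i_j,v,\Gamma_{j-1})\to\mathsf a_{j-1}\to\cdots
\]
Each arrow either forgets variables or adds a variable whose law, given the whole history, depends only on the current collection.

Forgetting lowers $\mathrm{Ent}$. Adding raises it, and by convexity of relative entropy the rise is at most the corresponding rise for the whole history. The initial value and the rises therefore sum to at most $\E^*[\Theta\log\Theta]\le A\log n$. As $\mathrm{Ent}\ge0$, so do the falls. For each arrow $\mathsf a\to\mathsf a'$, squared Hellinger distance is bounded by relative entropy:
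\[
\E^*\big(\sqrt{\Theta_{\mathsf a}}-\sqrt{\Theta_{\mathsf a'}}\big)^2\le|\mathrm{Ent}(\mathsf a)-\mathrm{Ent}(\mathsf a')| .
\]
Let $h_j$ be the sum of the left sides over the four arrows from $\mathsf a_j$ to $(\mathsf s_j^-,i_j)$. Then $\sum_jh_j\le2A\log n$.

Define $\bar\omega_j=\E^*[\Theta_{\mathsf a_j}\mid\mathsf s_j]$. Conditional root mean square given $\mathsf s_j$ is a contraction, so
\[
\E^*\big(\sqrt{\bar\omega_j}-\sqrt{\Theta_{\mathsf s_j}}\big)^2\le\E^*\big(\sqrt{\Theta_{\mathsf a_j}}-\sqrt{\Theta_{\mathsf a_j,u}}\big)^2 .
\]
Hence $\sqrt{\bar\omega_j}$ is within squared distance $3h_j$ of a function of $(\mathsf s_j^-,i_j)$. The index $i_j$ is uniform in $I_j$, and $a\mapsto\sqrt{1+a^2}$ is $1$-Lipschitz. Therefore the weight $\omega_j=1+\bar\omega_j\le n^{A+1}$ satisfies
\begin{equation}\label{eq:budget}
\E^*\omega_j=2,\qquad\E^*\,\frac1j\sum_{i\in I_j}\eta_i(\omega_j)\le3h_j .
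\end{equation}

\emph{Step 2: time averages.} Take $\tau$ from proposition~\ref{prop:micro}, with exponent $A+1$, and let $\tau'=n\tau$. For $F=x_i\cdot x_{i'}$, put $G=(1+\tau'\cL)^{-1}F$ and $f=2FG-G^2$. Since $2G\cL G\ge\cL(G^2)$ pointwise, we have $f\ge G^2+\tau'\cL(G^2)$. In particular $\E f\ge0$, and
\[
[F]_j^2\le2[G^2]_j+2\tau'^2[\cL G]_j^2\le2[f]_j-2\tau'[\cL(G^2)]_j+2\tau'^2[\cL G]_j^2 .
\]
For bounded $g$, the sum of $\cL g$ along the trajectory is $j$ times the sum of a martingale and a boundary term. So $[\cL g]_j$ has $L^2(\Pb^*)$ norm $O(n/\sqrt N)$. For a large enough polynomial $N$, the last two terms above contribute $O(1/n)$, even after multiplication by $\Theta\le n^A$.

Since $u$ is uniform and independent of $\mathsf a_j$, we have $\E^*[\Theta\,[f]_j\mid I_j]=\E[\bar\omega_jf]\le\E[\omega_jf]$. By \eqref{eq:var} and $\cE(G)\le C/\tau'$, this is at most $\|F\|^2_{\omega_j,\tau}+C/n$. Average over $i,i'$, and use proposition~\ref{prop:micro} and \eqref{eq:budget}. We get $\E^*[\Theta c_j]\le C(1/n+h_j)$. Summing over $j$ proves \eqref{eq:cond}.
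\end{proof}

Under the model, $Z<n^{-A}$ has probability at most $n^{-A}$. So lemma~\ref{lem:is} gives the conclusion of theorem~\ref{thm1} for the centered model.

\subsection{Proof of theorem~\ref{thm2}}

Take uniform $\pm1$ spins and $T_p(x_1,\dots,x_p)=\beta_px_1\cdots x_p$. Then $\cB=\xi'$ and $\psi(r)=\E\tanh(r+\sqrt r\,G)$, so hypothesis~\ref{hyp2} holds. Because $|\Phi(x)|$ is constant, the posterior is the Gibbs measure with couplings $Y$, and $Z$ is the partition function divided by its mean under pure noise. We must transfer the guarantee from the planted law of $Y$ to pure noise.

The function $\log Z$ is convex in $Y$, and its gradient is the posterior mean of $\Phi$. The overlap of two independent posterior samples has second moment at most that of an $R$-pair. Proposition~\ref{prop:micro} with $\omega=1$ thus gives $\E|\nabla\log Z|^2\le C$ under the planted law. Moreover $\E^*[Z/\Omega]\le1$, so proposition~\ref{prop:weight} bounds $Z$ polynomially with high probability. It follows that the set
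\[
\mathcal Y=\{\,1/8\le Z\le n^C,\ |\nabla\log Z|\le C\,\}
\]
has planted probability at least $1/2$. Its Gaussian measure is therefore at least $n^{-C}/2$.

By Gaussian concentration, pure noise lies within distance $O(\sqrt{\log n})$ of $\mathcal Y$ outside probability $n^{-A}$. In that case convexity gives $\log Z\ge-O(\sqrt{\log n})$, so $Z\ge1/n$. Given $Y$, both errors of the algorithm are at most $2$ in mean. Their averages under pure noise are thus at most $2n^{-A}$ plus $n$ times their planted averages. As $A$ is arbitrary, the theorem follows. \hfill$\blacksquare$

\section{Reduction to the centered model}

We return to model \eqref{eq:model} and prove theorem~\ref{thm1}. We explore the data along $O(\log n)$ directions chosen as in AMP. What remains is a centered model, up to a polynomial change of measure.

\subsection{Exploring the data}

The parameters $\sigma$, $T=O(\log n)$ and $s_n=L_0\log n/n$ are chosen below. Each occurrence of $\mathsf N$ denotes a fresh standard Gaussian matrix. Draw $Y^+=\mathsf N\in\R^{n\times d}$, and set $h_0=\tilde YS^{1/2}+\sqrt{s_n}\,Y^+$ and $r_0=S+s_n\Id$. Let $\pi_{t,i}$ be the law $\pi_{h,r}$ with $h$ the $i$-th row of $h_t$ and $r=r_t$. Let $m_t\in\R^{n\times d}$ be the matrix of the means of these laws. Put $\Pi_{-1}=0$ and $\Pi^\perp=\Id-\Pi$. For $t=0,\dots,T$, proceed as follows.
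\begin{enumerate}
\item Choose $E_t\in\R^{n\times d}$ with orthonormal columns, orthogonal to the earlier ones, such that $\Pi_t=\sum_{s\le t}E_sE_s^\T$ fixes $m_t$. Set
\[
U_t=m_t^\T E_t/\sqrt n,\qquad\hat U_t=U_t+\sigma\mathsf N/\sqrt n,\qquad\hat X_t=\sqrt n\sum_{s\le t}E_s\hat U_s^\T .
\]
\item For every $\ell$, form
\[
O_{t\ell}=\Pi_{t-1}^\perp Y_\ell E_t+\Pi_{t-1}(\hat X_tB_\ell\hat U_t+\mathsf N),\qquad
O'_{t\ell}=\Pi_t^\perp Y_\ell^\T E_t+\Pi_t(\hat X_tB_\ell^\T\hat U_t+\mathsf N).
\]
\item With $\Lambda_t=\cB(\hat U_t\hat U_t^\T)$, set
\[
h_{t+1}=h_t+\sum_\ell\big(O_{t\ell}\hat U_t^\T B_\ell^\T+O'_{t\ell}\hat U_t^\T B_\ell\big),\qquad r_{t+1}=r_t+\Lambda_t .
\]
\end{enumerate}
Finally set $Y'_\ell=\Pi_T^\perp(Y_\ell-\mathsf N_\ell)\Pi_T^\perp+\mathsf N_\ell$, with one fresh matrix $\mathsf N_\ell$ per view. Let $\zeta$ be the transcript $(\tilde Y,Y^+,(\hat U_t,O_{t\ell},O'_{t\ell})_{t,\ell})$. The data are a function of $(\zeta,Y')$, because
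\[
Y_\ell=\sum_t\big(\Pi_{t-1}^\perp O_{t\ell}E_t^\T+E_tO_{t\ell}'^\T\Pi_t^\perp\big)+\Pi_T^\perp Y'_\ell\Pi_T^\perp .
\]
Write $\bar X=X-m_{T+1}$ and $a_t=(X-m_t)^\T E_t$. We use three laws for $(X,\zeta,Y')$.
\begin{itemize}
\item $\mathsf P^\circ$ is the actual law.
\item $\mathsf P$ is the same, except that the guesses are correct: $Y^+=\sqrt{s_n}X+\mathsf N$, and $\sqrt n\,\hat U_t=X^\T E_t+G_t$ with $G_t$ standard Gaussian. The density $g=d\mathsf P/d\mathsf P^\circ$ is an explicit product of Gaussian likelihood ratios.
\item $\mathsf P'$ is the ideal law. Here $(X,\tilde Y,Y^+)$ is as under $\mathsf P$, and $\hat U_t$ is as under $\mathsf P^\circ$. Moreover $O_{t\ell}=XB_\ell\hat U_t+\mathsf N$ and $O'_{t\ell}=XB_\ell^\T\hat U_t+\mathsf N$, and $Y'_\ell$ is the off-diagonal part of $\bar XB_\ell\bar X^\T/\sqrt n$ plus noise.
\end{itemize}
Under $\mathsf P'$, the rows of $X$ given the first $t$ rounds are independent with laws $\pi_{t,i}$. Hence $(\bar X,Y')$ given $\zeta$ is a centered model.

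\subsection{The ideal exploration}

Let $\rho$ bound the support of $p_X$, and let $\mathcal C=\{\sum_t|\hat U_t|^2\le2\rho^2+1\}$.

\begin{lemma}[Convergence of the exploration]\label{lem:ideal}
There are $\sigma\ge2$ and $T=O(\log n)$ with the following properties under $\mathsf P'$.
\begin{itemize}
\item[(i)] $\E'[\one_{\mathcal C}\exp(2\sum_t|a_t|^2/\sigma^2)]\le n^C$, with $C$ independent of $L_0$.
\item[(ii)] Let $A'>0$ and let $L_0$ be large. On $\mathcal C$, outside probability $n^{-A'}$, we have $|\Pi_T\bar X|^2+|m_{T+1}-m_T|^2=O(\log n)$, and the recentered laws $\pi_{T+1,i}$ satisfy hypothesis~\ref{hyp2}. The limit $\psi_\infty$, the speed of convergence, $\Delta$ and $\theta$ are deterministic.
\end{itemize}
\end{lemma}

\begin{proof}
Stop the exploration before $\sum|\hat U_t|^2$ exceeds $2\rho^2+1$. This changes nothing on $\mathcal C$, and it ensures $\sum_t|\Lambda_t|\le C$. Let $\dot m_t=m_{t+1}-m_t$. Given the past and $\hat U_t$, the rows of $\dot m_t$ are independent and centered. The posterior mean is smooth in $(h,r)$, with bounded derivatives. So these rows are sub-Gaussian with variance proxy $C|\Lambda_t|$. Row $i$ has covariance $V_{t,i}\Lambda_tV_{t,i}+O(|\Lambda_t|^{3/2})$, where $V_{t,i}$ is the covariance of $\pi_{t,i}$. The last increment $\dot m_{T+1}:=\bar X$ has conditionally independent, centered and bounded rows.

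\emph{Proof of (i).} For fixed matrices $v=(v_t)$,
\[
\sum_t\langle v_t,a_t\rangle=\sum_{s=0}^{T+1}\Big\langle\dot m_s,\sum_{t\le\min(s,T)}E_tv_t^\T\Big\rangle .
\]
The inner sums are predictable and have norm at most $|v|$. Hence $\E'\exp(\sum_t\langle v_t,a_t\rangle)\le e^{C_1|v|^2}$, where $C_1$ does not depend on $\sigma$, $T$ or $L_0$. Integrating over a Gaussian $v$ with variance $1/(4C_1)$ gives $\E'\exp(\sum_t|a_t|^2/(8C_1))\le2^{d^2(T+1)/2}$. Take $\sigma^2\ge16C_1$.

\emph{Proof of (ii).} Sub-Gaussian concentration shows that, outside probability $n^{-A'}/2$ and for all $t$,
\begin{equation}\label{eq:conc}
n|\hat U_t-U_t|^2+|\Pi_T\bar X|^2=O(\log n),\qquad|\Pi_t\dot m_t|^2=O(|\Lambda_t|\log n),
\end{equation}
and $\frac1n\dot m_t^\T\dot m_t$ is within $o(|\Lambda_t|)$ of its conditional mean.

We also need a law of large numbers. Let $f$ be one of the functionals $mm^\T$ and $V\otimes V$ of a law on $\R^d$. Fix $r$. As long as $r_t\preceq r$, let $F_t(r)$ be the average over $i$ of the expected value of $f$ after $\pi_{t,i}$ is updated by a further Gaussian observation with signal-to-noise matrix $r-r_t$. This is a martingale in $t$, which we stop when $r_{t+1}\preceq r$ fails. Its initial value and its increments are averages of $n$ conditionally independent bounded terms. A further observation of strength $\eps$ changes $F_t$ by $O(\sqrt\eps)$. Hoeffding's inequality on a net of values of $r$ therefore gives
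\begin{equation}\label{eq:lln}
F_t(r)=\E f(\pi_{h,r})+o(1),
\end{equation}
uniformly over $t$ and bounded $r\succeq r_t$, outside probability $n^{-A'}/2$.

By \eqref{eq:conc}, $m_t^\T E_s/\sqrt n=\hat U_s+O(n^{-1/3})$ for $s\le t$. Since $\Pi_tm_t=m_t$, it follows that $\frac1nm_t^\T m_t=\sum_{s\le t}\hat U_s\hat U_s^\T+o(1)$. Also $U_{t+1}U_{t+1}^\T=\frac1n\dot m_t^\T\Pi_t^\perp\dot m_t$. With \eqref{eq:lln}, these two identities give
\begin{align}
r_{t+1}&=S+\cB(\psi(r_t))+o(1),\label{eq:orbit}\\
U_{t+1}U_{t+1}^\T&=\cK_{r_t}(\Lambda_t)+O(|\Lambda_t|^{3/2})+o(|\Lambda_t|).\label{eq:incr}
\end{align}

In case (a) of hypothesis~\ref{hyp1}, the orbits of state evolution from $0$ and from a large multiple of $\Id$ are monotone and converge to $r_\star$. By monotonicity of the map, convergence is uniform on bounded sets. So \eqref{eq:orbit} implies that, for every $\eps$, we have $|r_t-r_\star|\le\eps$ after a bounded number of rounds.

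In case (b), regard $Y^+$ as a round with $m_{-1}=0$ and $\Lambda_{-1}=s_n$. Fix a small $\delta>0$. While $r_{t+1}\le\delta$, \eqref{eq:incr} and instability give $\cB(U_{t+1}^2)\ge(1+2c)\Lambda_t$. If $L_0$ is large, \eqref{eq:conc} then gives $\Lambda_{t+1}\ge(1+c)\Lambda_t$, by induction. Thus $r_t$ exceeds $\delta$ within $C\log n$ rounds, where $C$ does not depend on $A'$ or $L_0$. The sequence $r_t$ is nondecreasing, and state evolution converges to $r_\star$ uniformly on compact subsets of $(0,\infty)$. The conclusion of case (a) follows from that round on.

Now let $\Delta_0=\sum_{j\ge0}(\cB\circ\cK_{r_\star})^j(\Id)$, and let $\lambda_t$ be the least number with $\Lambda_t\preceq\lambda_t\Delta_0$. Once $r_t$ and $r_{t+1}$ are close to $r_\star$, \eqref{eq:incr} and \eqref{eq:conc} give $\lambda_{t+1}\le\theta_0\lambda_t+O(\log n/n)$, for a fixed $\theta_0<1$. Choose $T=\lceil C\log n\rceil$, with $C$ depending only on the model. Then $|\Lambda_T|=O(\log n/n)$, so $|\dot m_T|^2=O(\log n)$. Also $r_{T+1}=r_\star+o(1)$.

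By \eqref{eq:lln}, the recentered priors have $\psi_\infty(\Lambda)=\psi(r_\star+\Lambda)-\psi(r_\star)$. If $q=\psi_\infty(\cB(q))$, then $r_\star+\cB(q)$ is a fixed point of state evolution. This forces $\cB(q)=0$, and so $q=0$. Finally, \eqref{eq:lln} gives the stability condition with $\Delta=\sum_{j\ge0}(\cK_{r_\star}\circ\cB)^j(\Id)$.
\end{proof}

\subsection{Proof of theorem~\ref{thm1}}

Run the exploration. Then run the sampler of section~\ref{sec:sampler} on the off-diagonal entries of $Y'$, with the recentered priors $\pi_{T+1,i}$. Let $(\bar X,\Omega')$ be its output, and let $\mathsf l'$ be the likelihood ratio of that centered model. Return $X=m_{T+1}+\bar X$, with weight
\[
\Omega=\Omega'\,\frac{g\;\mathsf l(X,D)}{\mathsf l'(\bar X,Y')\,\prod_i\frac{d\pi_{T+1,i}}{dp_X}(X_i)} .
\]
Given $(\zeta,Y')$, the mean of $\Omega f(X)$ is $\int fg\,\mathsf l\,dp_X^{\otimes n}$. For fixed $(X,D)$, the density $g$ averages to one over the exploration. So this is a weighted sampler.

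Under its tilted law, $(X,\zeta,Y')$ has law $\mathsf P$, and the inner run follows the backward chain of section~\ref{sec:sampler}. Let $\mathsf Q'$ be the law under which $\zeta$ has its $\mathsf P'$-marginal and $Y'$ is pure noise. Since $D$ is a function of $(\zeta,Y')$, the $\mathsf P^\circ$-posterior of $X$ given $(\zeta,Y')$ is $\mu_D$. Therefore
\begin{equation}\label{eq:factor}
\frac\Omega Z=\Omega'\cdot\frac{d\mathsf P}{d\mathsf P'}(X,\zeta,Y')\cdot\frac{d\mathsf Q'}{d\mathsf P^\circ}(\zeta,Y').
\end{equation}
We bound each factor by a polynomial, outside $\mathsf P$-probability $O(n^{-A})$.

\emph{The transcript.} Under $\mathsf P$, condition on $X$, on the past and on $\hat U_t$. The matrices $O_{t\ell}$ and $O'_{t\ell}$ use disjoint, unexplored parts of the noise. They are thus Gaussian with identity covariance. The mean of $O_{t\ell}$ differs from its ideal value by
\[
-n^{-1/2}\,\Pi_{t-1}^\perp XB_\ell G_t+\sum_{s<t}E_sG_s^\T B_\ell\hat U_t ,
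\]
and similarly for $O'_{t\ell}$. On the event $\sum_t|G_t|^2=O(\log n)$, the event $\mathcal C$ holds and the squared norms of these differences sum to $O(\log n)$. By the exponential martingale inequality, their total log-likelihood ratio is $O(\log n)$ outside probability $O(n^{-A})$.

The log-likelihood ratio of the guess $\hat U_t$ is
\[
-\tfrac12|G_t|^2+\frac{|a_t+G_t|^2}{2\sigma^2}+d^2\log\sigma\le\frac{|a_t|^2}{\sigma^2}+d^2\log\sigma .
\]
So there is an event inside $\mathcal C$, of $\mathsf P$-probability $1-O(n^{-A})$, on which
\[
\frac{d\mathsf P}{d\mathsf P'}(X,\zeta)\le n^C\exp\Big(\sum_t|a_t|^2/\sigma^2\Big),
\]
with $C$ independent of $L_0$. By lemma~\ref{lem:ideal}(i) and Cauchy--Schwarz, every event $\mathcal T$ depending on $(X,\zeta)$ satisfies
\[
\mathsf P(\mathcal T)\le O(n^{-A})+n^C\,\mathsf P'(\mathcal T\cap\mathcal C)^{1/2}.
\]
Choose $A'$ large, and then $L_0$. Outside $\mathsf P$-probability $O(n^{-A})$, the conclusions of lemma~\ref{lem:ideal}(ii) hold and $\sum_t|a_t|^2=O(\log n)$. The likelihood ratio of $Y^+$ is polynomial with the same probability. Hence so are $g$ and $\frac{d\mathsf P}{d\mathsf P'}(X,\zeta)$.

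\emph{The residual data.} Under $\mathsf P$, given $(X,\zeta)$, the matrix $Y'_\ell$ is Gaussian with identity covariance and mean $\Pi_T^\perp XB_\ell X^\T\Pi_T^\perp/\sqrt n$. We have
\[
\Pi_T^\perp X-\bar X=\Pi_T^\perp(m_{T+1}-m_T)-\Pi_T\bar X ,
\]
and the omitted diagonal has squared norm $O(1)$. So this mean is at squared distance $O(\log n)$ from the ideal one. The second factor in \eqref{eq:factor} is therefore polynomial.

\emph{The other two factors.} The third factor has $\mathsf P^\circ$-mean at most one, and $g$ is polynomial. By Markov's inequality, this factor is polynomial too. For the first factor, apply proposition~\ref{prop:weight} under $\mathsf P'$, conditionally on a transcript that satisfies hypothesis~\ref{hyp2}. Choose its exponent to exceed, by $A$, that of the bound on $d\mathsf P/d\mathsf P'$. The backward chain is the same under both laws, so $\Omega'$ is polynomial outside $\mathsf P$-probability $O(n^{-A})$.

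Lemma~\ref{lem:is} now proves the theorem. \hfill$\blacksquare$

\section{Conclusion and perspectives}

The single-letter recursion that describes estimation in the multiview model also gives a condition for computing the whole posterior. When it has one fixed point and that point is stable, sampling and evaluating the marginal likelihood take polynomial time. The argument does not follow a path of increasing side information, which is why it reaches the dynamical transition.

We prove no converse: hardness of sampling outside the uniqueness phase remains a prediction. The degree of our polynomial is not explicit and is likely to be large. We also do not bound the mixing time of Glauber dynamics, only the time it takes to forget the overlap from an equilibrium start. The two main steps use little beyond a cavity recursion and Bayes' rule. It would be interesting to carry them over to sparse graphical models, where the corresponding boundary is the reconstruction threshold.

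\begin{thebibliography}{99}
\bibitem{dia} J. Barbier, M. Dia, N. Macris, F. Krzakala, T. Lesieur, and L. Zdeborov\'a, ``Mutual information for symmetric rank-one matrix estimation: A proof of the replica formula,'' in \emph{NeurIPS}, 2016.
\bibitem{lelarge} M. Lelarge and L. Miolane, ``Fundamental limits of symmetric low-rank matrix estimation,'' \emph{Probab. Theory Related Fields}, 2019.
\bibitem{BR} J. Barbier and G. Reeves, ``Information-theoretic limits of a multiview low-rank symmetric spiked matrix model,'' in \emph{IEEE ISIT}, 2020.
\bibitem{CMX} H.-B. Chen, J.-C. Mourrat, and J. Xia, ``Statistical inference of finite-rank tensors,'' \emph{Ann. H. Lebesgue}, 2022.
\bibitem{RR} R. Rossetti and G. Reeves, ``Approximate message passing for the matrix tensor product model,'' arXiv:2306.15580.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn, and A. S. Wein, ``Degree-$o(n)$ optimality of approximate message passing,'' arXiv:2611.35830.
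\bibitem{KT} T. R. Kirkpatrick and D. Thirumalai, ``$p$-spin-interaction spin-glass models: Connections with the structural glass problem,'' \emph{Phys. Rev. B}, 1987.
\bibitem{LKZ} T. Lesieur, F. Krzakala, and L. Zdeborov\'a, ``Constrained low-rank matrix estimation: Phase transitions, approximate message passing and applications,'' \emph{J. Stat. Mech.}, 2017.
\bibitem{ghio} D. Ghio, Y. Dandi, F. Krzakala, and L. Zdeborov\'a, ``Sampling with flows, diffusion, and autoregressive neural networks from a spin-glass perspective,'' \emph{Proc. Natl. Acad. Sci.}, 2024.
\bibitem{EKZ} R. Eldan, F. Koehler, and O. Zeitouni, ``A spectral condition for spectral gap: Fast mixing in high-temperature Ising models,'' \emph{Probab. Theory Related Fields}, 2022.
\bibitem{ABXY} A. Adhikari, C. Brennecke, C. Xu, and H.-T. Yau, ``Spectral gap estimates for mixed $p$-spin models at high temperature,'' \emph{Probab. Theory Related Fields}, 2024.
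\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham, and T.-D. Vuong, ``Universality of spectral independence with applications to fast mixing in spin glasses,'' in \emph{SODA}, 2024.
\bibitem{EMS1} A. El Alaoui, A. Montanari, and M. Sellke, ``Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization,'' in \emph{FOCS}, 2022.
\bibitem{celentano} M. Celentano, ``Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy,'' \emph{Ann. Probab.}, 2024.
\bibitem{EMS2} A. El Alaoui, A. Montanari, and M. Sellke, ``Sampling from mean-field Gibbs measures via diffusion processes,'' arXiv:2310.08912.
\bibitem{MW} A. Montanari and Y. Wu, ``Posterior sampling in high dimension via diffusion processes,'' arXiv:2304.11449.
\bibitem{HMP} B. Huang, A. Montanari, and H. T. Pham, ``Sampling from spherical spin glasses in total variation via algorithmic stochastic localization,'' arXiv:2404.15651.
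\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman, and D. X. Wu, ``Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses,'' in \emph{STOC}, 2025.
\bibitem{DLSS} E. Davies, H. Lee, J. S. Sandhu, and J. Shi, ``Potential Hessian ascent III: Sampling the Sherrington--Kirkpatrick model at $\beta<1/2$,'' preprint, 2026.
\bibitem{MM} M. M\'ezard and A. Montanari, ``Reconstruction on trees and spin glass transition,'' \emph{J. Stat. Phys.}, 2006.
\bibitem{MS} A. Montanari and G. Semerjian, ``Rigorous inequalities between length and time scales in glassy systems,'' \emph{J. Stat. Phys.}, 2006.
\bibitem{LMRRW} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, and D. X. Wu, ``Locally stationary distributions: A framework for analyzing slow-mixing Markov chains,'' in \emph{FOCS}, 2024.
\bibitem{KV} C. Kipnis and S. R. S. Varadhan, ``Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions,'' \emph{Comm. Math. Phys.}, 1986.
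\bibitem{talagrand} M. Talagrand, \emph{Mean Field Models for Spin Glasses}, vols. I--II. Springer, 2011.
\bibitem{neal01} R. M. Neal, ``Annealed importance sampling,'' \emph{Stat. Comput.}, 2001.
\bibitem{neal94} R. M. Neal, ``An improved acceptance procedure for the hybrid Monte Carlo algorithm,'' \emph{J. Comput. Phys.}, 1994.
\bibitem{bolthausen} E. Bolthausen, ``An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model,'' \emph{Comm. Math. Phys.}, 2014.
\bibitem{RPD} G. Reeves, H. D. Pfister, and A. Dytso, ``Mutual information as a function of matrix SNR for linear Gaussian channels,'' in \emph{IEEE ISIT}, 2018.
\bibitem{DAM} Y. Deshpande, E. Abbe, and A. Montanari, ``Asymptotic mutual information for the balanced binary stochastic block model,'' \emph{Inf. Inference}, 2017.
\bibitem{CD} S. Chatterjee and P. Diaconis, ``The sample size required in importance sampling,'' \emph{Ann. Appl. Probab.}, 2018.
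\end{thebibliography}

\end{document}
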